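# Optimal Inapproximability of Vertex Expansion and Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, unless NP has quasi-polynomial time algorithms, neither the vertex expansion nor the treewidth of an $n$-vertex graph can be approximated within a factor of $(\log n)^{1/2-\epsilon}$, for any $\epsilon>0$. The exponent matches the $O(\sqrt{\log n})$-approximation algorithms of Feige, Hajiaghayi and Lee. Earlier hardness results, including those that assume the small set expansion hypothesis, rule out constant factors. Our lower bound also holds for finding a large induced vertex expander, even with a bicriteria guarantee.

The proof is self-contained. It amplifies a constant gap for the expansion of bipartite graphs, and then applies an isoperimetric inequality for symmetric functions.

## 1 Introduction

The vertex separator problem asks for a few vertices whose deletion breaks a given graph into large pieces with no edges between them. It is a basic step of divide and conquer algorithms on graphs, and it governs the treewidth.

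Let $G=(V,E)$ have $n$ vertices. For $S\subseteq V$, let $\partial S$ be the set of vertices outside $S$ that have a neighbor in $S$. The *vertex expansion* of $G$ is
$$\psi(G)=\min_{0<|S|\le n/2}\frac{|\partial S|}{|S|}.$$
The best known algorithms extend the semidefinite programming method of Arora, Rao and Vazirani [ARV09].

**Theorem 1.1** ([FHL08]). *Vertex expansion and treewidth can be approximated within a factor of $O(\sqrt{\log n})$ in polynomial time.*

The underlying relaxation has a matching integrality gap [FHL08]. This leaves open whether some other algorithm achieves, say, a factor of $\log\log n$. We show that the exponent $1/2$ cannot be improved.

**Motivations.** Oveis Gharan and Rezaei [OR15] introduced the problem of finding a set of at least $\delta n$ vertices that induces the best possible spectral expander. They sought guarantees that lose as little as possible in $n$ and $\delta$. Their evidence that a logarithmic loss is needed consists of an integrality gap and a connection to small set expansion. The same is true of most expansion problems: the algorithms lose a power of a logarithm, and no hardness result accounts for the loss. We account for it in the case of vertex expansion.

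**Problem Formulation.** Graphs are simple and unweighted unless stated otherwise. We study $\psi(G)$, the related width parameters, and the vertex version of the maximum induced expander problem,
$$\psi_\delta(G)=\max_{|S|\ge\delta n}\psi(G[S]).$$
QP denotes deterministic time $2^{\mathrm{polylog}(n)}$.

**Related Works.** Earlier lower bounds are of three kinds. The first starts from Khot's quasi-random PCP. It excludes approximation schemes for minimum bisection and uniform sparsest cut, provided that NP has no randomized subexponential algorithms [Kho06, AMS11].

The second assumes the small set expansion hypothesis [RS10]. It excludes every constant factor for balanced separator [RST12], vertex expansion [LRV13] and treewidth [WAPL14].

The third assumes only $\mathrm{P}\ne\mathrm{NP}$. Bonnet [Bon26a] excluded a factor of $1.00005$ for treewidth. A recent manuscript of OpenAI [OAI26] excludes every constant factor for uniform sparsest cut, and Bonnet [Bon26b] deduced the same for treewidth and many other parameters. To our knowledge, no lower bound of the form $(\log n)^{c}$ was known for vertex expansion or treewidth under any of these assumptions. We use ideas from [OAI26], credited below, but none of its theorems.

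### 1.1 Our reduction

A *system* $\mathcal S$ is a bipartite graph with nonempty sides $A$ and $B$. We write $\Gamma(T)\subseteq B$ for the neighborhood of $T\subseteq A$.

Given a system and an integer $m\ge4$, put $d=\lceil16\ln m\rceil$. A *state* is a sequence of $d$ multisets, each consisting of $m$ elements of $A$. An array $a\in A^{d\times m}$ defines a state $[a]$ by forgetting the order within each row.

> **The multiset graph $G(\mathcal S,m)$.** The vertices are the triples $v=(a,j,b)\in A^{d\times m}\times[d]\times B$. Let $e(v)$ consist of the state $[a]$ and of all states obtained from it by replacing $a_{j,m}$ with a neighbor of $b$. Two distinct vertices $v,v'$ are adjacent if $e(v)\cap e(v')\neq\emptyset$.

Our hard instances are multiset graphs of suitable systems.

### 1.2 Our Results

**Theorem 1.2.** *For every $\epsilon>0$ there is a deterministic quasi-polynomial time reduction from CNF formulas $\varphi$ to graphs $G$ with the following properties. The number $n$ of vertices depends only on the length of $\varphi$, and*

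1. *if $\varphi$ is satisfiable, then one can delete at most $n/(\log n)^{1-\epsilon}$ vertices so that every remaining component has at most $n/(\log n)^{1-\epsilon}$ vertices;*
2. *if $\varphi$ is unsatisfiable, then $\psi(G)\ge(\log n)^{-1/2-\epsilon}$.*

A *balanced vertex separator* is a set whose deletion leaves components with at most $n/2$ vertices. The *directed expansion* of a weighted digraph is the minimum, over nonempty proper vertex sets $W$, of the weight of the arcs leaving $W$ divided by $\min(|W|,|\overline W|)$.

**Theorem 1.3.** *Let $\epsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{QP}$, none of the following can be approximated within $(\log n)^{1/2-\epsilon}$ in polynomial time: vertex expansion, treewidth, pathwidth, treedepth, the minimum size of a balanced vertex separator, and directed expansion.*

The exponent is optimal for vertex expansion and treewidth by Theorem 1.1. It is also optimal for directed expansion, which has an $O(\sqrt{\log n})$-approximation [ACMM05].

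For induced expanders, the lower bound applies even to algorithms that return a smaller set and give no certificate of its expansion.

**Theorem 1.4.** *Let $0<\epsilon<1/2$. Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no polynomial time algorithm returns, for every graph $G$, a set $S$ with*
$$|S|\ge\frac{n}{(\log n)^{\epsilon/2}}\qquad\text{and}\qquad\psi(G[S])\ge\frac{\psi_{1/2}(G)}{(\log n)^{1/2-\epsilon}}.$$

### 1.3 Preliminaries

We write $\log$ for the binary logarithm. Random elements are uniform unless stated otherwise, and $\mu(T)$ is the density of $T$ in its ambient set. Norms are taken with respect to the uniform probability measure. We use the Efron–Stein inequality: a function $F$ of independent variables $y_j$ satisfies $\operatorname{Var}F\le\sum_j\mathbb E\operatorname{Var}_{y_j}F$.

A system is

- *$(\alpha,\beta)$-tight* if some $T\subseteq A$ has $\mu(T)\ge\alpha$ and $\mu(\Gamma(T))\le\beta$;
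- *$(\theta,\gamma)$-expanding* if every $T\subseteq A$ with $\mu(T)\ge\theta$ has $\mu(\Gamma(T))\ge\gamma$.

Replacing every element of $A$ by the same number of copies preserves both properties. So whenever we use $(\alpha,\beta)$-tightness we assume $|A|\ge1/\alpha$. By passing to a subset, we then take $\alpha\le\mu(T)\le2\alpha$.

## 2 Proof Overview

Suppose that $T\subseteq A$ and $\Gamma(T)$ both have density about $1/m$. Classify states by which of their multisets meet $T$. The class is constant on $e(v)$ for all but about a $1/m$ fraction of the vertices $v$, and the exceptional vertices form a separator.

Suppose instead that even tiny subsets of $A$ have large neighborhoods. Then $e(v)$ is likely to be split by a coloring of the states whenever a tiny fraction of the possible replacements change the color. Since the coloring is a symmetric function of each row, this happens with probability at least about $1/\sqrt m$. The gap between the two cases is about $\sqrt m$, while $\log n$ is about $m\log|A|$. Taking $m$ to be a large power of $\log|A|$ gives the exponent $1/2$. Section 3 carries out this argument. Raghavendra and Steurer [RS10] also hide a small set in a randomly ordered tuple, and our $d$ rows play the role of the Cartesian power in [Bon26b].

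This argument needs a very large gap between tight and expanding systems. Section 4 obtains one from an arbitrary constant gap, using two products. The AND product widens the gap, but it makes $\Gamma(T)$ much denser than $T$ in the tight case. The OR product repairs this. It shows that a member of any dense family of tuples can be assembled from two random candidates per coordinate, except at a bounded number of coordinates. Only those coordinates use the edges of the system.

Section 5 constructs the initial constant gap from 3-coloring, and Section 6 combines the pieces.

## 3 The Analysis of the Multiset Graph

We begin with an inequality in the spirit of Talagrand's [Tal93]. Symmetry allows a single coordinate on its right side.

**Lemma 3.1.** *If $F:A^m\to\{0,1\}$ is symmetric, then $\operatorname{Var}F\le\sqrt m\cdot\mathbb E\sqrt{\operatorname{Var}_{a_m}F}$.*

*Proof.* Let $D_i=\mathbb E[F\mid a_1,\dots,a_i]-\mathbb E[F\mid a_1,\dots,a_{i-1}]$, so that $\operatorname{Var}F=\sum_i\mathbb E[FD_i]$.

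Fix $a_1,\dots,a_{i-1}$ and write $D_i=g(a_i)$. By symmetry, for every $j\ge i$ the projection of $F$ onto the mean-zero functions of $a_j$ is $g(a_j)$. These projections are orthogonal, and the conditional variance of $F$ is at most $1/4$. Hence $\|g\|_2^2\le\frac1{4(m-i+1)}$.

Now apply Cauchy–Schwarz in the variable $a_i$, with all other variables fixed. Since $g$ has mean zero, we get
$$\mathbb E[FD_i]\le\frac{\mathbb E\sqrt{\operatorname{Var}_{a_i}F}}{2\sqrt{m-i+1}}.$$
The numerator does not depend on $i$, and $\sum_{j=1}^m\frac1{2\sqrt j}\le\sqrt m$. ∎

Let $G=G(\mathcal S,m)$ in the next two lemmas.

**Lemma 3.2.** *If $\mathcal S$ is $(1/m,\beta)$-tight, then $G$ has a vertex set $X$ with $\mu(X)\le\beta+2/m$ such that every component of $G-X$ has at most $|V(G)|/m$ vertices.*

*Proof.* Take $T$ with $1/m\le\mu(T)\le2/m$ and $\mu(\Gamma(T))\le\beta$. Let $X$ consist of the vertices $(a,j,b)$ with $a_{j,m}\in T$ or $b\in\Gamma(T)$. Define the *pattern* of a state as the set of indices of its multisets that meet $T$.

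If $v=(a,j,b)\notin X$, then $a_{j,m}$ and all its replacements lie outside $T$.So all states in $e(v)$ have the pattern of $[a]$. It follows that this pattern is constant on each component of $G-X$.

A random row misses $T$ with probability $(1-\mu(T))^m\in[1/16,1/2]$. Therefore every pattern has probability at most $(15/16)^d\le1/m$. ∎

**Lemma 3.3.** *Let $0<\kappa\le1$. If $\mu(\Gamma(S))\ge\kappa\sqrt{\mu(S)}$ for every $S\subseteq A$, then $\psi(G)\ge\frac{\kappa}{8d\sqrt m}$.*

*Proof.* Let $P\subseteq V(G)$ with $0<\mu(P)\le1/2$, and let $Q=V(G)\setminus(P\cup\partial P)$. We may assume $\mu(\partial P)\le1/4$, so that $\mu(Q)\ge1/4$.

Let $F$ be the indicator of the set of states $\bigcup_{v\in P}e(v)$. Then $F=1$ on $e(v)$ for $v\in P$, and $F=0$ on $e(v)$ for $v\in Q$. Thus every $v$ for which $F$ is nonconstant on $e(v)$ belongs to $\partial P$. Moreover, as a function of a random array, $F$ has variance at least $\mu(P)\mu(Q)\ge\mu(P)/4$.

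Fix $j$ and all entries of $a$ other than $a_{j,m}$. The value of $F$ splits the choices of $a_{j,m}$ into two classes. Let $S\subseteq A$ be the smaller one, so that $\mu(S)\ge\operatorname{Var}_{a_{j,m}}F$. If $a_{j,m}\notin S$ and $b\in\Gamma(S)$, then $F$ is nonconstant on $e(a,j,b)$. Therefore
$$\mu(\partial P)\ge\frac{\kappa}{2d}\sum_{j=1}^d\mathbb E\sqrt{\operatorname{Var}_{a_{j,m}}F}\ge\frac{\kappa}{2d\sqrt m}\sum_{j=1}^d\mathbb E\operatorname{Var}_{\text{row }j}F\ge\frac{\kappa}{2d\sqrt m}\cdot\frac{\mu(P)}4 .$$
The second inequality is Lemma 3.1, applied with the other rows fixed. The third is Efron–Stein. ∎

## 4 The Gap Amplification

For $0\le r\le k$, the *AND product* $\mathcal S^{k,r}$ has sides $A^k$ and $B^r$. Tuples $a$ and $b$ are adjacent if there are indices $i_1<\dots<i_r$ such that $a_{i_j}$ is adjacent to $b_j$ for every $j$. Its analysis is an induction of Sauer–Shelah type, like the one for the Littlestone dimension [BPS09].

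**Lemma 4.1.** *Let $1\le r\le k$ and $0<\theta<1$.*

1. *If $\mathcal S$ is $(\alpha,\beta)$-tight, then $\mathcal S^{k,r}$ is $(\alpha^k,\beta^r)$-tight.*
2. *If $\mathcal S$ is $(\theta,\gamma)$-expanding, then $\mathcal S^{k,r}$ is $(\min(k^r,2^k)\,\theta^{k-r},\gamma^r)$-expanding.*

*Proof.* The first part holds because $\Gamma(T^k)\subseteq\Gamma(T)^r$.

For the second, let $P(k,r)=\Pr[\mathrm{Bin}(k,\theta)>k-r]$. For $1\le r\le k$ we have
$$P(k,r)\le\binom k{r-1}\theta^{k-r+1}<\min(k^r,2^k)\,\theta^{k-r}.$$
We prove by induction on $k$ that, for $0\le r\le k$, every $T\subseteq A^k$ with $\mu(T)>P(k,r)$ has $\mu(\Gamma(T))\ge\gamma^r$. This is trivial for $r=0$. For $r\ge1$,
$$P(k,r)=\theta P(k-1,r)+(1-\theta)P(k-1,r-1),$$
and $P(k-1,r)\ge P(k-1,r-1)$.

Let $T_a\subseteq A^{k-1}$ be the section of $T$ with first coordinate $a$. If $\mu(T_a)>P(k-1,r)$ for some $a$, then $r\le k-1$. In this case we skip the first coordinate and apply induction to $T_a$.

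Otherwise, the recurrence shows that $S=\{a:\mu(T_a)>P(k-1,r-1)\}$ has density at least $\theta$. So $\mu(\Gamma(S))\ge\gamma$. For each $b_1\in\Gamma(S)$, choose a neighbor $a\in S$. By induction applied to $T_a$, at least a $\gamma^{r-1}$ fraction of the tuples starting with $b_1$ lie in $\Gamma(T)$. ∎

The *OR product* $\mathcal S^\vee$ has parameters $0<\theta,\gamma<1$ and an integer $p\ge1$. Put
$$\eta=\theta^2/36,\qquad J=\lceil6/\eta\rceil,\qquad t=\lceil\ln(6J)/\gamma\rceil. \tag{1}$$
Its sides are $A^p$ and $A^{2p}\times B^{Jt}$. A tuple $a$ is adjacent to $(c,b)$ if every $a_i$ either equals an entry of $c$ or is adjacent to an entry of $b$. The special steps in the next proof resemble the boosters of sharp threshold theory [Fri99].

**Lemma 4.2.**

1. *If $\mathcal S$ is $(\alpha,\beta)$-tight and $p\alpha\le1$, then $\mathcal S^\vee$ is $(p\alpha/2,\,4p\alpha+Jt\beta)$-tight.*
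2. *If $\mathcal S$ is $(\eta/p,\gamma)$-expanding, then $\mathcal S^\vee$ is $(\theta,1/2)$-expanding.*

*Proof.* For the first part, take $T_0\subseteq A$ with $\alpha\le\mu(T_0)\le2\alpha$ and $\mu(\Gamma(T_0))\le\beta$. The tuples with an entry in $T_0$ have density at least $1-e^{-p\alpha}\ge p\alpha/2$. Each of their neighbors $(c,b)$ has an entry in $T_0$ or in $\Gamma(T_0)$. A union bound finishes this part.

For the second part, let $T\subseteq A^p$ have density at least $\theta$, and let $(c,b)$ be random. Divide $c$ into $p$ pairs, and divide $b$ into $J$ batches of size $t$. We build a tuple $a$ one coordinate at a time, revealing pairs and batches only when we use them.

Let $M(a_1,\dots,a_i)$ be the fraction of the completions of this prefix that lie in $T$. At step $i$, define
$$D(x)=M(a_1,\dots,a_{i-1},x)-M(a_1,\dots,a_{i-1}),\qquad S=\{x\in A:D(x)\ge\eta\}.$$
Note that $\mathbb ED=0$ and $|D|\le1$. There are two kinds of steps.

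- If $\mu(S)\ge\eta/p$, the step is *special*. Open the next batch, and choose $a_i\in S$ adjacent to one of its entries. If this is impossible, or no batch is left, declare the run *spoiled* and choose any $a_i\in S$.
- Otherwise the step is *ordinary*. Let $a_i$ be the element of the $i$-th pair with the larger value of $D$.

If the run is not spoiled, then $a$ is adjacent to $(c,b)$. Let $Z_i=D(a_i)$, and let $z_i$ be its expectation given the past.

Consider an ordinary step, and condition on the past. Let $D',D''$ be the two independent values of $D$. Put $\nu=\mathbb ED_+=\mathbb ED_-$, where the subscripts denote positive and negative parts. Jensen's inequality gives
$$z_i=\tfrac12\mathbb E|D'-D''|\ge\tfrac12\mathbb E|D|=\nu.$$
Since $\mu(S)<\eta/p$, we have $\nu\le2\eta$ and $\mathbb ED_+^2\le\eta\nu+\eta/p$. Also $Z_i^2\le(D'_+)^2+(D''_+)^2+D'_-D''_-$. Hence
$$\mathbb E[Z_i^2\mid\text{past}]\le2\eta\nu+2\eta/p+\nu^2\le4\eta z_i+2\eta/p. \tag{2}$$

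Every $z_i$ is nonnegative, and $\mathbb E\sum_iz_i=\mathbb E\sum_iZ_i\le1$ because the latter sum telescopes. Let $W$ be the sum of $Z_i-z_i$ over the ordinary steps. The kind of each step is determined by the past, so $W$ is a sum of martingale differences. By (2), $\mathbb EW^2\le6\eta$. Since $\mathbf 1[a\in T]=\mu(T)+\sum_iZ_i\ge\theta+W$, Chebyshev's inequality gives
$$\Pr[a\notin T]\le6\eta/\theta^2=1/6.$$

A special step has $z_i\ge\eta$, so the expected number of special steps is at most $1/\eta$. We therefore run out of batches with probability at most $1/6$. At a special step $\mu(\Gamma(S))\ge\gamma$, so an opened batch fails with probability at most $(1-\gamma)^t\le1/(6J)$. Altogether, with probability at least $1/2$ the run is not spoiled and $a\in T$. In that event $(c,b)\in\Gamma(T)$. ∎

We now apply the products in the order AND, OR, AND. Related bipartite gaps were derived from a variant of the unique games conjecture in [BK09], and from the small set expansion hypothesis in [Man18].

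**Proposition 4.3.** *Fix constants $0<\theta_0<\alpha_0<1$ and $0<\beta_0<\gamma_0<1$, and an integer $L\ge10$. Let $\mathcal S$ be a system with $N$ vertices, and let $m=2^{L^2s}$ for a positive integer $s$. In time $N^{O(\log m)}$ one can construct a system $\mathcal S^*$ such that*

1. *if $\mathcal S$ is $(\alpha_0,\beta_0)$-tight, then $\mathcal S^*$ is $(1/m,\,2m^{-1+6/L})$-tight;*
2. *if $\mathcal S$ is $(\theta_0,\gamma_0)$-expanding, then every subset $S$ of the left side of $\mathcal S^*$ has $\mu(\Gamma(S))\ge m^{-1/L}\sqrt{\mu(S)}$.*

*Proof.* Put $\rho=2^{2-L}$ and $\theta=2^{-3L^2}$, and define $\eta,J$ by (1). Since $\beta_0<\gamma_0$, there is a constant $r\ge1$ with
$$J(1+\ln(6J))(\beta_0/\gamma_0)^r\le\rho.$$
Since $\theta_0<\alpha_0<1$, there is then a constant $k\ge r$ with
$$k^r\theta_0^{k-r}\le\eta\alpha_0^k\qquad\text{and}\qquad\alpha_0^k\le\rho/2.$$
Write $\alpha=\alpha_0^k$, $\beta=\beta_0^r$ and $\gamma=\gamma_0^r$. By Lemma 4.1, the system $\mathcal S_1=\mathcal S^{k,r}$ is $(\alpha,\beta)$-tight in the first case and $(\eta\alpha,\gamma)$-expanding in the second.

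Let $\mathcal S_2$ be the OR product of $\mathcal S_1$ with parameters $\theta$, $\gamma$ and $p=\lfloor\rho/\alpha\rfloor$. We have $\rho/2\le p\alpha\le\rho$, $Jt\beta\le\rho$ and $\eta/p\ge\eta\alpha$. By Lemma 4.2, $\mathcal S_2$ is $(2^{-L},2^{5-L})$-tight in the first case and $(2^{-3L^2},1/2)$-expanding in the second. Its size is $N^{O(1)}$.

Let $\mathcal S_3=\mathcal S_2^{\,Ls,(L-1)s}$. We have
$$2^{(5-L)(L-1)s}\le m^{-1+6/L},\qquad2^{Ls}\,2^{-3L^2s}\le m^{-2},\qquad2^{-(L-1)s}\ge m^{-1/L}.$$
By Lemma 4.1, $\mathcal S_3$ is $(1/m,m^{-1+6/L})$-tight in the first case and $(m^{-2},m^{-1/L})$-expanding in the second.

To obtain $\mathcal S^*$, make $m$ copies of each right vertex of $\mathcal S_3$, and join one of these copies to the entire left side. This raises the density of each neighborhood by at most $1/m$, which proves part 1. It also gives every nonempty $S$ a neighborhood of density at least $1/m$. That proves part 2 when $\mu(S)\le m^{-2}$, and the expansion of $\mathcal S_3$ proves it for larger $S$. ∎

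## 5 The Initial Gap

Khot's PCP [Kho06] gives a constant gap between tight and expanding systems, by a reduction of subexponential size. Here we obtain one of quasi-polynomial size.

**Proposition 5.1.** *There are absolute constants $0<\theta_0<\alpha_0<1$ and $0<\beta_0<\gamma_0<1$ with the following property. Given a graph $H$ on $\{0,1\}^\ell$, one can construct in time $2^{O(\ell^2)}$ a system that is $(\alpha_0,\beta_0)$-tight if $H$ is 3-colorable, and $(\theta_0,\gamma_0)$-expanding otherwise. The sizes of its sides depend only on $\ell$.*

The plan of this section comes from [OAI26]. That paper encodes tables by matrix minors, corrects an oracle so that line identities hold everywhere for most directions, adds mixing parity queries, and decodes order-preserving valuations with prescribed means. Allowing quasi-polynomial size makes a short, complete proof possible. The vanishing test follows [ABSSW25]. The correction lemma combines the grid argument of [RS96] with local minimality as in [DELLM22].

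### 5.1 Two tests

Let $D=17$, and let $\mathbb F=\mathbb F_q$, where $q$ is a sufficiently large constant power of $4$. Put $s=2\ell^2$ and
$$\mathcal V=\mathbb F^{\ell\times\ell}\times\mathbb F^{\ell\times\ell}\times\mathbb F^s.$$
A random *direction* is $u=(ab^\top,a'b'^\top,y)$, where the five vectors are independent and uniform. Its law is invariant under multiplication by nonzero scalars.

A nonzero linear form vanishes at $u$ with some probability $p_0\le2/q$. The corresponding eigenvalue of the walk $x\mapsto x+u$ is $p_0-\frac{1-p_0}{q-1}$. So all real functions $f,f'$ on $\mathcal V$ satisfy
$$\big|\mathbb E[f(x)f'(x+u)]-\mathbb Ef\cdot\mathbb Ef'\big|\le\frac2q\|f\|_2\|f'\|_2. \tag{3}$$
The same holds when the factor $\mathbb F^s$ is omitted.

An $\mathbb F$-valued function $f$ has *degree at most $r$ along $u$* if, for every $x$, the map $t\mapsto f(x+tu)$ is a polynomial of degree at most $r$. Interpolating one variable at a time gives the following fact.

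**Fact 5.2.** *If $f$ has degree at most $r_i$ along $u_i$ for each $i$, then $f(x+\sum_it_iu_i)$ is a polynomial of degree at most $r_i$ in each $t_i$. In particular, $f$ has degree at most $\sum_ir_i$ along every linear combination of the $u_i$.*

For matrices $X,X'\in\mathbb F^{\ell\times\ell}$, let $Z(X,X')\in\mathbb F^s$ list their off-diagonal entries and the values $X_{ii}^2-X_{ii}$ and $X_{ii}'^2-X'_{ii}$. It vanishes when both are diagonal 0/1 matrices.

To *lift* a function on a Boolean cube, write it as a multilinear polynomial and replace each monomial $\prod_{i\in S}x_i$ by the principal minor indexed by $S$. The lift agrees with the function on diagonal 0/1 matrices. Let $\Phi(X,X')$ be the lift of the adjacency function of $H$, evaluated at the block diagonal matrix $M=\mathrm{diag}(X,X')$.

Take a binary quadratic form $Q$ over $\mathbb F$ that vanishes only at the origin, and put
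$$R(a,b)=Q(a^3-1,\;a^2+ab+b^2).$$
This polynomial has degree $6$. It vanishes exactly when $a$ and $b$ are distinct cube roots of unity.

A *proof* is a map $\pi=(g,h):\mathcal V\to\mathbb F^2$. We test it in two ways.

- **Line test.** Pick $x$ and a direction $u$. Accept if both coordinates of $t\mapsto\pi(x+tu)$ have degree at most $D$.
- **Coloring test.** Pick $(X,X',Y)\in\mathcal V$ and $W\in\mathbb F^{\ell\times\ell}\times\mathbb F^s$. Accept if
$$h(X,X',Y+Z(X,X'))-h(X,X',Y)=\Phi(X,X')\,R\big(g(X,W),g(X',W)\big). \tag{4}$$

Every queried point is uniform in $\mathcal V$.

**Lemma 5.3.** *If $H$ is 3-colorable, then some proof always passes both tests.*

*Proof.* Color $H$ with the cube roots of unity, and let $g(X,X',Y)=g(X)$ be the lift of the coloring. Let $\Delta_S$ denote the principal minors of $M$. Let $\mathcal P_r$ be the span of the products of at most $r$ minors of $M$, not necessarily principal. Put $\mathcal I_r=\{\langle Z,P\rangle:P\in\mathcal P_r^{\,s}\}$.

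Laplace expansion gives $\Delta_S-M_{ii}\Delta_{S\setminus i}\in\mathcal I_1$ for $i\in S$. It follows that $M_{ii}\Delta_S-\Delta_{S\cup i}\in\mathcal I_2$ for all $i$ and $S$. Indeed, for $i\notin S$ this is the same formula, and for $i\in S$ we multiply the formula by $M_{ii}-1$. Thus, for $i\in S'$,
$$\Delta_S\Delta_{S'}-\Delta_{S\cup i}\Delta_{S'\setminus i}\in\mathcal I_3.$$
Repeating this gives $\Delta_S\Delta_{S'}-\Delta_{S\cup S'}\in\mathcal I_3$.

The right side of (4) is a linear combination of products of at most seven principal minors. So it is congruent modulo $\mathcal I_8$ to some $\sum_Sc_S\Delta_S$. It vanishes on all diagonal 0/1 matrices, so every $c_S$ is zero. Hence it equals $\langle Z,P\rangle$ for some $P\in\mathcal P_8^{\,s}$, and $h=\langle Y,P\rangle$ satisfies (4).

A direction changes $M$ by a matrix of rank at most two, so every minor has degree at most two along it. Therefore $g$ and $h$ have degree at most $17$ along every direction. ∎

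### 5.2 Soundness of the tests

Let $K=D+2$.

**Lemma 5.4.** *Let $\eta>0$ be sufficiently small in terms of $q$. Suppose that $f_0:\mathcal V\to\mathbb F$ has degree at most $D$ on a random line $t\mapsto x+tu$ with probability at least $1-\eta$. Then there is a function $f$ that differs from $f_0$ on at most an $\eta$ fraction of the points, and has degree at most $D$ along a set of directions of probability at least $1-q^K\eta$.*

*Proof.* A random *probe* $p$ consists of a direction $u$ and distinct nonzero scalars $t_1,\dots,t_{K-1}$. Put $v_0=0$ and $v_i=t_iu$, and define
$$L_pf(x)=f(x)-\sum_{i\ge1}c_if(x+v_i),$$
where the $c_i$ are the Lagrange coefficients for interpolating at $0$. Thus $L_pf(x)=0$ exactly when the $K$ values fit a polynomial of degree at most $D$. The operators $L_p$ commute. So for a second probe $p'$,
$$L_pf(x)-L_{p'}f(x)=\sum_{i\ge1}c'_iL_pf(x+v'_i)-\sum_{i\ge1}c_iL_{p'}f(x+v_i). \tag{5}$$

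For a function $f$ and a set $\mathcal G$ of directions, let $w(x)=\Pr_p[u\in\mathcal G,\ L_pf(x)\ne0]$ and $\bar w=\mathbb Ew$. Choose $f$ and $\mathcal G$ to minimize
$$\bar w+\Pr_x[f(x)\ne f_0(x)]+q^{-K}\Pr[u\notin\mathcal G].$$
The minimum is at most $\eta$, so it suffices to prove $\bar w=0$. Suppose that $\bar w>0$.

Deleting a direction from $\mathcal G$ does not lower the objective. Hence $\Pr[L_pf(x)\ne0\mid u]\le q^{-K}$ for every $u\in\mathcal G$. There are at most $q^{K-1}$ choices of scalars. So for every probe with $u\in\mathcal G$, the support of $L_pf$ has density at most $1/q$.

Let $\mathcal H=\{x:w(x)\ge1/(4K)\}$. We first show that $\mu(\mathcal H)\ge\bar w/(4K)$. Sample $(x,p)$ conditioned on $u\in\mathcal G$ and $L_pf(x)\ne0$, and take an independent probe $p'$. By (3), each term of the first sum in (5) is nonzero with probability at most $3/q$. So with probability at least $1/2$, this sum vanishes and $u'\in\mathcal G$. In that event, $L_{p'}f$ is nonzero at one of the points $x+v_i$ with $0\le i<K$.

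Thus $\mathbb E\sum_iw(x+v_i)\ge1/2$. Points outside $\mathcal H$ contribute at most $1/4$ to this sum. We conditioned on an event of probability $\bar w$, so each $x+v_i$ lies in $\mathcal H$ with probability at most $\mu(\mathcal H)/\bar w$. This proves the claim.

Next let $x$ be uniform in $\mathcal H$, and let $p,p'$ be independent probes. By (3) and $\|w\|_2^2\le\bar w$, for $i\ge1$ we have
$$\mathbb Ew(x+v_i)\le\bar w+\frac2q\sqrt{\bar w/\mu(\mathcal H)}\le\eta+\frac{4\sqrt K}q.$$
So (5) gives
$$\Pr[L_pf(x)\ne L_{p'}f(x)]\le2q^K\eta+2K\Big(\eta+\frac{4\sqrt K}q\Big)<\frac1{4K}.$$
Hence there are $x\in\mathcal H$ and $a\in\mathbb F$ with $\Pr_p[L_pf(x)\ne a]<1/(4K)$. Since $x\in\mathcal H$, we have $a\ne0$. Subtracting $a$ from the single value $f(x)$ lowers $w(x)$ from at least $3/4$ to at most $1/4$.

Probes with $u=0$ never fail. For $u\ne0$, the $K$ sampled points are distinct and exchangeable, and failure does not depend on their order. So the samples that involve $x$ contribute exactly $Kw(x)/|\mathcal V|$ to $\bar w$. The change therefore lowers the objective by at least $(K/2-1)/|\mathcal V|>0$, a contradiction. ∎

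For the rest of this section, $o(1)$ denotes a quantity that tends to zero as $\eta\to0$, uniformly in $H$ and $\ell$, with $q$ fixed.

**Lemma 5.5.** *If $\eta$ is a sufficiently small constant and some proof passes each test with probability at least $1-\eta$, then $H$ is 3-colorable.*

*Proof.* Correct $g$ and $h$ by Lemma 5.4. Both now have degree at most $D$ along a set $\mathcal G$ of directions of probability $1-o(1)$, and (4) still holds with probability $1-o(1)$. Fix $Y$ and $W$ such that the difference $f(X,X')$ of the two sides of (4) has support of density at most $1/4$. We bound the degree of $f$ along most directions $(v,v')$.

Fix $\omega\in\mathbb F\setminus\{0,1\}$. The directions $(v,v'',y)$ and $(\omega v,v'',y)$ have the same law. So with probability $1-o(1)$ over $v$, both lie in $\mathcal G$ for some $v''$ and $y$. By Fact 5.2, $g$ then has degree at most $2D$ along $(v,0,0)$. The same holds along $(v',0,0)$.

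With probability $1-o(1)$ over $(v,v')$, more than half of all $y$ satisfy $(v,v',y)\in\mathcal G$. Then every $(0,0,y)$ is a difference of two members of $\mathcal G$. So $h$ has degree at most $2D$ along every $(0,0,y)$, and at most $3D$ along $(v,v',0)$. Since $Z(X+tv,X'+tv')$ has the form $z_0+tz_1+t^2z_2$, Fact 5.2 bounds the degree of the left side of (4) by $3D+2D+4D$. Altogether, $f$ has degree at most $12D+2$ along a set of directions of probability $1-o(1)$.

Suppose that $f\ne0$. From any point of its support, a step by a random nonzero multiple of a random direction stays in the support with probability at least $1-o(1)-\frac{12D+2}{q-1}$. By (3), the average of this probability over the support is at most $1/4+2/q$. This is a contradiction, so $f=0$ everywhere.

At diagonal 0/1 matrices the left side of (4) vanishes. Therefore $x\mapsto g(\mathrm{diag}(x),W)$ assigns distinct cube roots of unity to the ends of every edge of $H$. ∎

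### 5.3 From tests to systems

A *position* is a pair $z=(x,c)\in\mathcal V\times\mathbb F^2$. A proof $\pi$ assigns to it the bit $(-1)^{\operatorname{Tr}\langle c,\pi(x)\rangle}$, where $\operatorname{Tr}:\mathbb F\to\mathbb F_2$ is the trace. We let the two tests read $\pi(x)$ through the bits whose $c$ lies in a fixed $\mathbb F_2$-basis of $\mathbb F^2$. We add a third test, with $k=55$ queries. Note that $k$ is odd and $k\ge3(D+1)$.

- **Parity test.** Pick $x$, a direction $u$ and distinct $t_1,\dots,t_k\in\mathbb F$, and put $x_i=x+t_iu$. Pick $(c_1,\dots,c_k)$ uniformly subject to $\sum_i\langle c_i,p(t_i)\rangle=0$ for all polynomial maps $p:\mathbb F\to\mathbb F^2$ of degree at most $D$. Accept if the bits at the positions $z_i=(x_i,c_i)$ have product $1$.

Each $z_i$ is uniform, and the proof of Lemma 5.3 always passes. We regard the answers to a test as strings indexed by its queries, even if some positions coincide. The three tests then accept exactly $q^{2(D+1)}$, $q^7$ and $2^{k-1}$ answers, whatever their random choices.

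Define five types of *statements*.

- A *literal* $(z,a)$ asserts that the bit at $z$ is $a\in\{\pm1\}$.
- For each of the three tests, a *conjunction* consists of an outcome of its random choices and an accepted answer. It asserts that the queried bits form this answer.
- A *disjunction* is the negation of a conjunction of the parity test.

A conjunction with queries $z_i$ and answer $a$ *implies* each literal $(z_i,a_i)$. Each literal $(z_i,-a_i)$ *implies* the corresponding disjunction. Extend implication reflexively and transitively.

Let $A_i$ be the set of statements of type $i$. Under a proof that passes all tests, the true statements in $A_i$ have a fixed constant density $\alpha_i\in(0,1)$. Put $\lambda=(\sum_i1/\alpha_i)^{-1}$.

The left side of our system is $A=A_1\times\dots\times A_5$. The right side $B$ contains equally many copies of each statement within a type, with multiplicities chosen so that type $i$ has density $\lambda/\alpha_i$. A tuple in $A$ is adjacent to every copy of every statement implied by one of its entries.

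*Proof of Proposition 5.1.* The system can be built in time $2^{O(\ell^2)}$. Put $\alpha_0=\prod_{i=1}^5\alpha_i$ and $\beta_0=5\lambda<1$. If $H$ is 3-colorable, take the proof of Lemma 5.3. Tuples of true statements are adjacent only to true statements, so the system is $(\alpha_0,\beta_0)$-tight.

Conversely, suppose that $\mu(T)\ge\alpha_0-\eta$ and $\mu(\Gamma(T))<\beta_0+\eta$. We show that $H$ is 3-colorable if $\eta$ is a small enough constant. This proves the proposition with $\theta_0=\alpha_0-\eta$ and $\gamma_0=\beta_0+\eta$.

Let $U$ be the set of statements in $\Gamma(T)$, and let $U_i=U\cap A_i$. The set $U$ is closed under implication, and $T\subseteq\prod_iU_i$. So the five ratios $\mu(U_i)/\alpha_i$ have product at least $1-o(1)$ and sum at most $5+o(1)$. By the equality case of the AM–GM inequality and compactness,
$$\mu(U_i)=\alpha_i+o(1)\quad\text{for every }i. \tag{6}$$

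Write
$$\mathbf 1[(z,a)\in U]=\tfrac12\big(1+\tau(z)+a\sigma(z)\big),\qquad(\tau(z),\sigma(z))\in\{(\pm1,0),(0,\pm1)\}.$$
By (6), $\mathbb E\tau=o(1)$. Let $\rho=\mathbb E\tau^2$. This is the fraction of positions at which $U$ contains both literals or neither. We claim that $\rho=o(1)$.

A parity conjunction in $U$ has all its literals $(z_i,a_i)$ in $U$. A disjunction outside $U$ has all the literals $(z_i,-a_i)$ outside $U$. By (6), each of these two events has probability $2^{1-k}+o(1)$. Averaging over the answers $a$ with product $1$ gives, for both signs,
$$\mathbb E\prod_i(1\pm\tau(z_i))+\mathbb E\prod_i\sigma(z_i)\ge2-o(1).$$
Average the two inequalities and use $\mathbb E\prod_i\sigma(z_i)\le1-\rho$. We obtain
$$\rho\le o(1)+\sum_{\substack{\emptyset\ne I\subseteq[k]\\|I|\text{ even}}}\mathbb E\prod_{i\in I}\tau(z_i). \tag{7}$$

Fix such a set $I$. Let $\tau_x=\tau(x,\cdot)$, and let $\hat\tau_x$ be its Fourier transform on $\mathbb F^2$. Averaging over the $c_i$ gives
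$$\mathbb E_c\prod_{i\in I}\tau(z_i)=\sum_p\prod_{i\in I}\hat\tau_{x_i}(p(t_i)),$$
where $p$ ranges over the maps of degree at most $D$ with $p(t_i)=0$ for all $i\notin I$.

*The term $p=0$.* Put $f(x)=\hat\tau_x(0)$. Then $|f|\le1$, $\mathbb Ef=o(1)$ and $\mathbb Ef^2\le\rho$. On a fixed line, let $m_1$ and $m_2$ be the averages of $f$ and $f^2$. The sum of $\prod_{i\in I}f(x_i)$ over all $(t_i)_{i\in I}$ is $(qm_1)^{|I|}$. The tuples with a repetition contribute at most $\binom k2q^{|I|-1}m_2$ in absolute value, and at least half of the tuples have no repetition. So the average over distinct $t_i$ is at most $2m_1^2+k^2m_2/q$. Over a random line, $\mathbb Em_2\le\rho$, and (3) gives $\mathbb Em_1^2\le3\rho/q+o(1)$.

*The terms $p\ne0$.* These occur only if $|I|\ge k-D\ge2(D+1)$. Fix the line and the $t_i$ with $i\in I$. Since $k$ is odd, there is an index $j\notin I$. A given $p\ne0$ vanishes at $t_j$ with probability at most $D/(q-k)$. Split $I$ into two halves. The values on either half determine $p$, so Cauchy–Schwarz and Parseval give
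$$\sum_{\deg p\le D}\prod_{i\in I}|\hat\tau_{x_i}(p(t_i))|\le\prod_{i\in I}\|\tau_{x_i}\|_2.$$
Every factor on the right is at most $1$. Keeping two of them shows that the product has expectation at most $\rho$. So these terms contribute at most $D\rho/(q-k)$.

Thus (7) gives $\rho\le C\rho/q+o(1)$, with $C$ independent of $q$. Taking $q\ge2C$ proves the claim.

Let $\pi$ be the proof whose basis bits are given by $\sigma$, with arbitrary values where $\sigma=0$. Consider the line test or the coloring test, and let $i$ be the type of its conjunctions. The test makes a constant number of queries, and each has $\tau\ne0$ with probability at most $q^2\rho=o(1)$. If all queries of an outcome have $\tau=0$, then at most one conjunction of that outcome lies in $U$, and none does unless $\pi$ is accepted. Hence
$$\mu(U_i)\le\alpha_i\Pr[\pi\text{ is accepted}]+o(1).$$
By (6), $\pi$ passes both tests with probability $1-o(1)$. Lemma 5.5 now shows that $H$ is 3-colorable. ∎

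## 6 Proofs of the Main Theorems

Throughout, we may assume that $\epsilon<1/2$ and that the input is sufficiently long.

*Proof of Theorem 1.2.* Reduce $\varphi$ to 3-coloring, and pad the graph to $2^\ell$ vertices, where $\ell=O(\log|\varphi|)$ depends only on $|\varphi|$. Proposition 5.1 gives a system with $N=2^{O(\ell^2)}$ vertices.

Fix an integer $L\ge9/\epsilon$, and let $m$ be the least power of $2^{L^2}$ that is at least $(\log N)^L$. Apply Proposition 4.3, and output $G=G(\mathcal S^*,m)$. Its number of vertices satisfies
$$m\le\log n=O(m\log^2m\cdot\log N)\le m^{1+2/L}.$$
The reduction takes quasi-polynomial time, and all sizes depend only on $|\varphi|$.

If $\varphi$ is satisfiable, Lemma 3.2 applies. The deleted set and each remaining component have density at most
$$4m^{-1+6/L}\le m^{-1+7/L}\le(\log n)^{-1+9/L}.$$
If $\varphi$ is unsatisfiable, Lemma 3.3 gives
$$\psi(G)\ge\frac{m^{-1/2-1/L}}{8d}\ge m^{-1/2-2/L}\ge(\log n)^{-1/2-2/L}.$$
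Both bounds suffice, since $9/L\le\epsilon$. ∎

For the remaining two proofs, apply Theorem 1.2 with $\epsilon/5$ in place of $\epsilon$. Put
$$k=n(\log n)^{-1+\epsilon/5}\qquad\text{and}\qquad\psi_0=(\log n)^{-1/2-\epsilon/5}.$$
In the satisfiable case, let $X$ be the deleted set. Given $S$ with $|S|\ge4k$, collect components of $G[S]-X$ until they contain at least $|S|/4$ vertices. They then contain at most $|S|/2$ vertices, and their boundary in $G[S]$ lies in $X$. So
$$\psi(G[S])\le4k/|S|\qquad\text{whenever }|S|\ge4k. \tag{8}$$

*Proof of Theorem 1.3.* For each parameter we exhibit a gap of $\Omega(\psi_0n/k)$, which exceeds $(\log n)^{1/2-\epsilon}$ by an unbounded factor. For vertex expansion, use (8) with $S=V$.

Let $\mathrm{sep}(G)$ be the minimum size of a balanced vertex separator. It is standard that $\mathrm{sep}\le\mathrm{tw}+1\le\mathrm{pw}+1\le\mathrm{td}$. In the satisfiable case, $\mathrm{td}(G)\le2k$. In the unsatisfiable case, consider a balanced vertex separator with at most $n/4$ vertices. Some union of the remaining components has between $n/4$ and $n/2$ vertices, and its boundary lies in the separator. So $\mathrm{sep}(G)\ge\psi_0n/4$.

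For directed expansion, replace each vertex $v$ by an arc $v^-\to v^+$ of weight $1$. Add an arc $u^+\to v^-$ of weight $n$ whenever $u=v$ or $uv\in E$. A set $W$ with an outgoing arc of weight $n$ has ratio at least $1$.

The other sets $W$ correspond to the partitions $V=P\cup Y\cup Q$ with no edge between $P$ and $Q$. Here $W$ contains both copies of $v$ for $v\in P$, only $v^-$ for $v\in Y$, and neither for $v\in Q$. The ratio of $W$ is
$$\frac{|Y|}{|Y|+2\min(|P|,|Q|)}.$$
In the unsatisfiable case this is at least $\psi_0/3$. In the satisfiable case, the partition used for (8) with $S=V$ has ratio $O(k/n)$. ∎

*Proof of Theorem 1.4.* Suppose that such an algorithm exists. Given a formula, set its first variable in both ways, and pad the resulting formulas $\varphi_0,\varphi_1$ to equal length. Theorem 1.2 gives graphs $G_0,G_1$ with the same number $n$ of vertices. Run the algorithm on their disjoint union, and let $S$ be its output.

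Suppose that exactly one formula, $\varphi_i$, is unsatisfiable. Then the union has $\psi_{1/2}\ge\psi_0$. So $S$ induces a graph of vertex expansion $\Omega((\log n)^{-1+4\epsilon/5})$, which in particular is connected. If $S$ were contained in $G_{1-i}$, then (8) would bound this expansion by $O((\log n)^{-1+7\epsilon/10})$. Hence $S$ is contained in $G_i$.

We therefore continue with $\varphi_1$ if $S\subseteq V(G_0)$, and with $\varphi_0$ otherwise. This step preserves satisfiability. Repeating it for every variable, and checking the final assignment, decides SAT in quasi-polynomial time. ∎

## 7 Discussion

We have determined the exponent of $\log n$ in the approximability of vertex expansion, directed expansion and treewidth. Several questions remain.

First, our graphs have large degrees, and the reduction depends on the fact that deleting one vertex $v$ pays for all the replacements in $e(v)$. It gives no lower bound for undirected edge expansion or for the spectral objective of [OR15], and it does not prove the small set expansion hypothesis. Whether the algorithm of [ARV09] is optimal remains open.

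Second, the multiset graph has more than $|A|^m$ vertices. A version of polynomial size would be the main step towards the same bounds under $\mathrm{P}\ne\mathrm{NP}$.

Finally, Theorem 1.4 already applies at $\delta=1/2$. It would be interesting to know how the best ratio for induced vertex expanders grows as $\delta$ decreases.
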